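\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{open}{Open Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\OO}{\widetilde{O}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\stBP}{\mathrm{stBP}}

\title{Fully Dynamic Reachability in Truly Sublinear Time\\
at Every Polynomial Density}
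\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a directed graph with $n$ nodes and $m$ edges that undergoes edge insertions and deletions, a reachability query can always be answered by an $O(m)$-time graph search. Data structures based on dynamic matrix inverse are polynomially faster on dense graphs. Their bounds stop at $n^{1.25}$ however fast matrices can be multiplied, and for sparser graphs no polynomial improvement over graph search was known.

We show that graph search can be beaten at every polynomial density. For every $\eps>0$ there is a $\delta>0$ such that fully dynamic reachability with $m\ge n^{1+\eps}$ edges can be solved with $O(m^{1-\delta})$ amortized update time and $O(n^{1+\eps/2})$ query time. Under the $k$-Cycle hypothesis this range of densities is best possible. It follows that incremental and decremental $s$-$t$ bottleneck paths take $O(m^{2-\delta})$ total time at every polynomial density, whereas combinatorial algorithms conditionally need $m^{2-o(1)}$ time [Saha, Vassilevska Williams, Xu and Ye, 2024].

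The main tool is a data structure for matrix products whose preprocessing time is almost linear in the size of the \emph{input}. In characteristic $2$, two $n\times D$ matrices $X,Y$ with $D\ge n^\eps$ can be preprocessed in $O(n^{1+\eps}D)$ time so that any entry of $XY^{\top}$ is available in $O(D/n^\delta)$ time. Consequently, an arbitrary matrix with polynomially many nonzeros per row can be applied to a small batch of vectors in polynomially less than one operation per nonzero and vector.
\end{abstract}

\section{Introduction}

Reachability is the simplest path problem in directed graphs, and a special case of shortest paths and bottleneck paths. In \emph{fully dynamic reachability}, a graph with $n$ nodes and at most $m$ edges undergoes edge insertions and deletions, and a query asks whether a given node can currently reach another one. The trivial solution stores the graph and runs a search for each query, in $O(m)$ time.

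The problem has a long history; see Table~\ref{tbl}. The whole transitive closure can be maintained in $O(n^2)$ time per update \cite{DI00,San04}. Roditty and Zwick \cite{RZ08,RZ16} gave algorithms designed for sparse graphs, but their update times are at least $m$. Sankowski \cite{San04} used dynamic matrix inverse to support both updates and queries in $O(n^{1.495})$ time. Van den Brand, Nanongkai and Saranurak \cite{BNS19} improved this to
\[
 \OO\big(n^{a+b}+n^{\omega(1,a,b)-a}+n^{\omega(1,1,b)-b}\big)
\]
for parameters $0\le a\le b\le 1$.\footnote{$\OO$ suppresses polylogarithmic factors, and $\omega(\cdot,\cdot,\cdot)$ is the exponent of rectangular matrix multiplication.} This is $O(n^{1.405})$ with the matrix multiplication bounds of 2024, and it benefits from later progress such as \cite{OAI26}. It can never drop below $n^{1.25}$, because the three exponents are at least $a+b$, $1+b-a$ and $2-b$.

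On the negative side, the $k$-Cycle hypothesis rules out $O(m^{1-\delta})$ time per operation when $m=n^{1+o(1)}$; see \cite{AHRVW19,GVW20}. For $m=n^{1.1}$, say, we know of no earlier algorithm that is polynomially faster than graph search, even on acyclic graphs.

\begin{open}\label{q:reach}
For which densities $m$ can fully dynamic reachability be solved with $O(m^{1-\delta})$ update and query time, for some $\delta>0$?
\end{open}

Saha, Vassilevska Williams, Xu and Ye \cite{SVXY24} asked the corresponding question for weighted path problems in \emph{partially} dynamic graphs, which undergo only insertions or only deletions. They proved conditional $m^{2-o(1)}$ lower bounds on the total time, at every sparsity. Their bound for exact distances assumes the Minimum-Weight $4$-Clique hypothesis, which Alman and Vassilevska Williams have since refuted \cite{AV26}. Their bound for the $s$-$t$ bottleneck path problem ($\stBP$) concerns combinatorial algorithms and assumes the Combinatorial $4$-Clique hypothesis. They also reduced partially dynamic $\stBP$ to fully dynamic reachability, obtaining total time $O(mn^{1.405})$. This beats recomputation only on dense graphs.

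\begin{open}\label{q:bp}
Can algebraic algorithms solve partially dynamic $\stBP$ in $O(m^{2-\delta})$ total time on sparse graphs as well?
\end{open}

\paragraph{Truly Sublinear Time at Every Polynomial Density.}
Our main result answers Open Question~\ref{q:reach}.

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1]$ there is a $\delta>0$ such that the following holds for $n^{1+\eps}\le m\le n^2$. An initially empty $n$-node directed graph that never has more than $m$ edges can be maintained under edge insertions and deletions in $O(m^{1-\delta})$ amortized time per update, so that reachability between any two nodes can be tested in $O(n^{1+\eps/2})$ time. The algorithm is Monte Carlo and works against an adaptive adversary.
\end{theorem}

The query time is $O(m^{1-\eps/4})$, so both operations are truly sublinear in $m$. Under the $k$-Cycle hypothesis, the saving must vanish as $\eps\to0$ (Remark~\ref{rem:opt}).

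\begin{table}[t]
\centering\small
\begin{tabular}{l|l|l|l}
\hline
Update & Query & Both truly sublinear in $m$ if & Reference\\
\hline\hline
$1$ & $m$ & never & graph search\\
$n^2$ & $1$ & never & \cite{DI00,San04}\\
$m\sqrt n$ & $\sqrt n$ & never & \cite{RZ08}\\
$m$ & $n$ & never & \cite{RZ16}\\
$n^{1.495}$ & $n^{1.495}$ & $m\ge n^{1.495+\eps}$ & \cite{San04}\\
$n^{1.405}$ $[n^{1.25}]$ & $n^{1.405}$ $[n^{1.25}]$ & $m\ge n^{1.405+\eps}$ $[m\ge n^{1.25+\eps}]$ & \cite{BNS19}\\
$m^{1-\delta}$ & $n^{1+\eps/2}$ & $m\ge n^{1+\eps}$ & Theorem~\ref{thm:main}\\
\hline
\end{tabular}
\caption{Fully dynamic reachability in general directed graphs, up to polylogarithmic factors. Some bounds are amortized. The exponent $1.405$ is the value reported in \cite{SVXY24}. Brackets show the limit of what faster matrix multiplication could give.}
\label{tbl}
\end{table}

\subsection{Matrix Products and Variants of Reachability}

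\paragraph{A New Data Structure for Matrix Products.}
Alman and Vassilevska Williams \cite{AV26} showed that two $n\times D$ integer matrices $X,Y$ with $D\le n^{1/18}$ can be preprocessed in $O(n^2/D^{0.063})$ time so that each entry of $XY^{\top}$ takes $O(D^{0.437})$ time. Smaller savings are available up to $D=n^{0.12}$, and up to $D=n^{0.17}$ by \cite{Maj26}. These preprocessing times are slightly below the size of the \emph{output}, so they pay off only when a fairly dense set of entries is wanted. For sparse graphs we need preprocessing close to the size of the input.

\begin{theorem}\label{thm:mm}
For every $\eps\in(0,1]$ there is a $\delta>0$ such that the following can be done deterministically, over any field $\F$ of characteristic $2$ and for any $D\ge n^\eps$.
\begin{enumerate}
\item[(a)] Matrices $X,Y\in\F^{n\times D}$ can be preprocessed in $O(n^{1+\eps}D)$ time so that any entry of $XY^{\top}$ can be computed in $O(D/n^\delta)$ time.
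\item[(b)] Any $n\times n$ matrix with $m$ nonzero entries can be multiplied by an $n\times D$ matrix in $O\big((n^{1+\eps}+m/n^\delta)D\big)$ time.
\end{enumerate}
\end{theorem}

For square matrices, part (a) gives truly sublinear queries after $O(n^{2+\eps})$ preprocessing, whatever the value of $\omega$. It also gives truly subquadratic preprocessing for every $D=n^{\alpha}$ with $0<\alpha<1$. The title of a very recent preprint \cite{Dual26} announces subquadratic data structures beyond the dual exponent. We have not seen its full text, so we cannot say how far it overlaps with our results.

\paragraph{New Dynamic Algorithms.}
Combined with the reduction of \cite{SVXY24}, Theorem~\ref{thm:main} answers Open Question~\ref{q:bp}. It has further consequences.

\begin{theorem}\label{thm:more}
For every $\eps\in(0,1]$ there is a $\delta>0$ such that, on directed graphs with $n$ nodes and at most $m$ edges, where $n^{1+\eps}\le m\le n^2$, there are Monte Carlo algorithms for
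\begin{enumerate}
\item[(a)] incremental and decremental $\stBP$ in $O(m^{2-\delta})$ total time;
\item[(b)] fully dynamic strong connectivity and cycle detection in $O(m^{1-\delta})$ amortized time per update;
\item[(c)] fully dynamic exact distance queries for distances up to $n^\delta$, with positive integer weights, in $O(m^{1-\delta})$ amortized time per operation.
\end{enumerate}
\end{theorem}

These results are qualitative: in our proofs $1/\delta$ is a tower of exponentials of height $O(1/\eps)$. We do not obtain an algorithm for exact distances with large weights.

\paragraph{Techniques and Their Origins.}
The dynamic algorithm maintains a matrix inverse, following Sankowski \cite{San04}. It stores the inverse with a low-rank correction whose factors come from sparse linear systems; a related approach for sparse acyclic graphs appears in \cite{KS23}. On acyclic graphs these systems are triangular, and Theorem~\ref{thm:mm} solves a batch of them in sublinear time each. For general graphs we maintain an equivalent graph of logarithmic cycle rank \cite{Egg63}, with polylogarithmically many changes per update on average. This step uses the logarithmic method \cite{BS80} and, as in \cite{RZ08,RZ16}, the strongly connected components of nested versions of the graph.

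The idea of writing each entry of a product as a few \emph{shared} products plus a few \emph{private} ones comes from \cite{AV26}; see also the simplification by Karingula and Lovett \cite{KL26}. Our contribution is an identity for many independent products in which the number of shared products is almost the number of inputs. Its pattern of cancellations is inspired by Sch\"onhage's identity \cite{Sch81}. It uses lattice points on a sphere, as in \cite{Beh46,DGY11}, and it evaluates polynomials at points of an extension field along lines, as in \cite{BKW19,BGKM22}.

\subsection{Preliminaries}

Graphs are directed and have no loops or parallel edges. The bound $m$ is known in advance, and fully dynamic graphs start empty. We abbreviate ``strongly connected component'' to SCC. For a matrix $Z$, we write $Z[S,S']$ for the submatrix with rows $S$ and columns $S'$, and $Z[S]$ for the rows in $S$.

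We use the word RAM. In Theorem~\ref{thm:mm} a field operation has unit cost. The dynamic algorithms use fields of polynomial size, where an operation takes $\OO(1)$ time. Monte Carlo means that all answers in a polynomially long sequence of operations are correct with probability $1-n^{-c}$, for any chosen constant $c$. Hidden constants may depend on all fixed parameters, and $n$ is assumed to be large.

Apart from textbook facts, we use one earlier result.

\begin{theorem}[\cite{BCK24}]\label{thm:scc}
There is a deterministic algorithm that maintains the SCCs of a directed graph with $n$ nodes and $m$ edges under edge deletions in $(m+n)^{1+o(1)}$ total time.
\end{theorem}

\subsection{Organization}

Section~\ref{sec:reach} derives Theorem~\ref{thm:main} from Theorem~\ref{thm:mm}. Section~\ref{sec:mm} proves Theorem~\ref{thm:mm} and can be read on its own. Section~\ref{sec:more} treats bottleneck paths and the other variants.

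\section{A Truly Sublinear Algorithm for Fully Dynamic Reachability}\label{sec:reach}

We first solve the problem for graphs that are close to acyclic, and then remove this restriction. We need Theorem~\ref{thm:mm} for submatrices of all sizes.

\begin{corollary}\label{cor:sub}
For every $\gamma\in(0,1)$ there is a $\delta>0$ such that, for $n'\le n$ and $D\ge n^\gamma$, a matrix with at most $n'$ rows and columns and $m'$ nonzero entries can be applied to $D$ vectors in $O\big((n'n^\gamma+m'/n^\delta)D\big)$ time, in characteristic $2$.
\end{corollary}

\begin{proof}
If $n'\le n^\gamma$, then $m'\le n'n^\gamma$ and the naive algorithm suffices. Otherwise apply Theorem~\ref{thm:mm}(b) with size $n'$ and $\eps=\gamma$. If it provides the constant $\delta'$, then $\delta=\gamma\delta'$ works.
\end{proof}

\subsection{Graphs with a Shallow Ranking}

\begin{definition}
A \emph{shallow ranking} of an $n$-node graph assigns to each node a rank in $\{0,\dots,O(\log n)\}$ so that every strongly connected induced subgraph has exactly one node of largest rank.
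\end{definition}

An acyclic graph has a shallow ranking with all ranks zero. A shallow ranking of a graph is also one of its reverse.

\begin{proposition}\label{prop:ranked}
For every $\gamma\in(0,1)$ there is a $\delta>0$ such that the following holds. Let $H$ be an initially empty $n$-node graph that is updated in rounds, each consisting of any number of edge insertions and deletions. Suppose that after each round $H$ has at most $m$ edges, and a fixed known function is a shallow ranking of $H$. Then there is a Monte Carlo data structure with amortized time $\OO(n^{1+\gamma}+m/n^\delta)$ per edge update that, between rounds, reports the reachability relation on any given set of $O(n^\gamma)$ nodes in $\OO(n^{1+2\gamma})$ time. It works against an adaptive adversary.
\end{proposition}

Give each edge of $H$ a weight in a field of characteristic $2$. Let $A$ be the weighted adjacency matrix, and put $Z=I-A$. The ranking lets us solve linear systems in $Z$ with essentially one pass over the edges.

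\begin{lemma}\label{lem:solve}
For every $\gamma\in(0,1)$ there is a $\delta>0$ such that, given $H$ with a shallow ranking and an $n\times D$ matrix $B$ with $D\ge n^\gamma$, we can compute $Z^{-1}B$ in $\OO\big((n^{1+\gamma}+m/n^\delta)D\big)$ time. The algorithm succeeds whenever certain principal minors of $Z$ are nonzero. There are at most $n$ of them, and their index sets do not depend on the weights.
\end{lemma}

\begin{proof}
We describe a recursive procedure that takes a node set $S$ and a right-hand side $B$, and solves $Z[S,S]X=B$. If $|S|\le1$, it returns $B$. Otherwise there are two cases.

\emph{Case 1: $H[S]$ is not strongly connected.} List $S$ by SCCs in topological order. Let $S_2$ be the SCC containing the middle node of the list, and let $S_1$ and $S_3$ be the nodes before and after it. Then $|S_1|,|S_3|\le|S|/2$, and $Z[S,S]$ is block upper triangular. Recursively solve, in this order,
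\begin{align*}
Z[S_3,S_3]X[S_3]&=B[S_3],\\
Z[S_2,S_2]X[S_2]&=B[S_2]-Z[S_2,S_3]X[S_3],\\
Z[S_1,S_1]X[S_1]&=B[S_1]-Z[S_1,S_2]X[S_2]-Z[S_1,S_3]X[S_3].
\end{align*}
The products on the right are computed by Corollary~\ref{cor:sub} with $n'=|S|$.

\emph{Case 2: $H[S]$ is strongly connected.} Let $c$ be its node of largest rank, and put $S'=S\setminus\{c\}$. A single recursive call, with one additional column, gives
\[
 Y=Z[S',S']^{-1}B[S'] \qquad\text{and}\qquad z=Z[S',S']^{-1}Z[S',c].
\]
Since $Z[c,c]=1$, the solution is
\[
 X[c]=\frac{B[c]-Z[c,S']\,Y}{1-Z[c,S']\,z},\qquad X[S']=Y-z\,X[c].
\]
This takes $O(|S|)$ operations per column. The denominator equals $\det Z[S,S]/\det Z[S',S']$. By induction, the procedure is correct provided $\det Z[S,S]\ne0$ for every set $S$ that falls in Case 2. Each such set removes a different node, so there are at most $n$ of them.

Case 2 lowers the largest rank. A recursive call of Case 1 either halves the set or passes to a strongly connected set. Hence the recursion has depth $O(\log n)$, and there are always $D+O(\log n)=O(D)$ columns. The sets at any one depth are disjoint, so the sizes of all sets sum to $O(n\log n)$. Each edge takes part in at most one product of Case 1, because its endpoints are separated afterwards. The arithmetic therefore fits in the stated bound. Finding all SCCs and submatrices takes $\OO(m+n)$ time, which also fits if we take $\delta\le\gamma$.
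\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ranked}]
Let $\F$ be a field of characteristic $2$ whose size is a sufficiently large polynomial in $n$. Every inserted edge gets a fresh uniformly random weight in $\F$. Put $k=\lceil n^\gamma\rceil$. We store a copy $Z_0$ of the matrix $Z$ from the end of some earlier round, together with a representation
\begin{equation}\label{eq:rep}
 Z_0^{-1}=M+LR,\qquad L\in\F^{n\times r},\quad R\in\F^{r\times n},\quad r\le n.
\end{equation}
Initially $Z_0=M=I$, stored implicitly, and $r=0$. We also list the $p$ edge updates made since the copy was taken. Each changes one entry, so $Z=Z_0+PQ$, where each column of $P\in\F^{n\times p}$ and each row of $Q\in\F^{p\times n}$ has at most one nonzero entry.

\paragraph{Updates.}
At the end of a round we do the following.
\begin{enumerate}
\item If $p<k$, do nothing.
\item If $p\ge k$ and $r+p\le n$, compute $Z^{-1}P$ and $QZ_0^{-1}$ by Lemma~\ref{lem:solve}, applying it to the reverse of the old graph for the second product. Since
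\[
 Z^{-1}=Z_0^{-1}-(Z^{-1}P)(QZ_0^{-1}),
\]
appending $p$ columns to $L$ and $p$ rows to $R$ gives a representation of $Z^{-1}$.
\item If $p\ge k$ and $r+p>n$, compute $M=Z^{-1}$ by Lemma~\ref{lem:solve} with $B=I$, and set $r=0$.
\end{enumerate}
In the last two cases we then set $Z_0=Z$ and clear the list. Step 2 solves for $O(p)$ columns and is charged to the $p$ listed updates. Step 3 solves for $n$ columns and is charged to the $r+p>n$ updates since its previous execution, or since the start. This proves the amortized bound.

\paragraph{Queries.}
Add the endpoints of the $p<k$ listed updates to the query set, and call the result $W$. By~\eqref{eq:rep}, we can compute $Z_0^{-1}[W,W]$ with $O(k^2n)$ operations. The Woodbury identity
\[
 Z^{-1}=Z_0^{-1}-Z_0^{-1}P\,(I+QZ_0^{-1}P)^{-1}\,QZ_0^{-1}
\]
then gives $Z^{-1}[W,W]$ with $O(k^3)$ more operations. The matrix inverted here has determinant $\det Z/\det Z_0$. We report that $u$ reaches $v$ if and only if $Z^{-1}[u,v]\ne0$.

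\paragraph{Correctness.}
Regard the weights as indeterminates. Every principal minor of $Z$ is a polynomial of degree at most $n$ with constant term $1$. The power series $Z^{-1}[u,v]=\sum_{j\ge0}A^j[u,v]$ is zero if $u$ does not reach $v$. Otherwise the monomial of a simple path from $u$ to $v$ has coefficient $1$. Thus $\det Z\cdot Z^{-1}[u,v]$ is a polynomial of degree at most $n$ that is nonzero exactly when $u$ reaches $v$.

Fix the adversary's random choices, and consider the operations it would issue if all answers were correct. This sequence does not depend on the weights. On it, the algorithm errs only if one of polynomially many fixed nonzero polynomials of degree at most $n$ vanishes at the weights. By the Schwartz--Zippel lemma and a union bound, with high probability none does. In that event the actual interaction follows this sequence, and all answers are correct.
\end{proof}

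\subsection{Removing the Ranking Assumption}

Replacing the inside of every SCC by a star would give a shallow ranking. However, a single update could then change $\Omega(m)$ edges, again and again. We avoid this by grouping edges by age. Within a group the SCCs only split, and the stars touch only the endpoints of the group's own edges.

\begin{lemma}\label{lem:rank}
Let $G=(V,E)$ be a fully dynamic graph with $n$ nodes and at most $m$ edges, and let $1\le k\le n\le m$. We can deterministically maintain a set $\cB\subseteq E$ of at most $k$ edges, and a graph $H$ on a fixed superset of $V$ with $O(n\log n)$ nodes and $O(m+n\log n)$ edges, such that after each update:
\begin{enumerate}
\item for $u,v\in V$, the node $u$ reaches $v$ in $H$ if and only if it does so in $G-\cB$;
\item a fixed known function is a shallow ranking of $H$.
\end{enumerate}
Amortized per update of $G$, the graph $H$ undergoes $O(\log^2n)$ edge updates, and the running time is $m^{1+o(1)}/k+n^{1+o(1)}$.
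\end{lemma}

\begin{proof}
Let $\lambda$ be the least integer with $2^\lambda k\ge m$. We partition the current edges into the buffer $\cB$ and levels $E_0,\dots,E_\lambda$. An inserted edge goes to $\cB$, and a deleted edge is removed from its part. After update number $jk$, let $i\le\lambda$ be maximal with $2^i\mid j$. We move all edges of $\cB,E_0,\dots,E_{i-1}$ into $E_i$ and \emph{restart} levels $0,\dots,i$.

Level $i$ restarts once every $2^ik$ updates; call the time between two restarts a \emph{period}. We always have $|E_i|\le2^ik$. This is clear for $i=\lambda$. For $i<\lambda$, the set $E_i$ receives edges only when $j$ is an odd multiple of $2^i$, and all of $\cB,E_0,\dots,E_i$ were empty $2^ik$ updates earlier.

\paragraph{Construction.}
Let $G_i=(V,E_i\cup\dots\cup E_\lambda)$, so that $G_0=G-\cB$. During a period of level $i$, the graph $G_i$ only loses edges, and we maintain its SCCs by Theorem~\ref{thm:scc}. The \emph{terminals} of level $i$ are the endpoints of the edges that were in $E_i$ at the start of the period. The SCCs of $G_i$ partition them into \emph{classes}. Level $i$ owns $n$ auxiliary nodes and contributes the following edges to $H$:
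\begin{itemize}
\item for each class, edges in both directions between its members and an auxiliary node reserved for it, called its \emph{center};
\item each edge of $E_i$ whose endpoints are in different classes.
\end{itemize}
Let $H_i$ consist of the edges contributed by levels $i,\dots,\lambda$, so that $H=H_0$. Nodes of $V$ have rank $0$, and auxiliary nodes of level $i$ have rank $\lambda+1-i$.

\paragraph{Correctness.}
The graphs $H_i$ and $G_i$ have the same reachability relation on $V$. Indeed, for $i'\ge i$ each edge of $E_{i'}$ is either in $H_i$ or can be replaced by two edges through a center. Conversely, any two neighbors of a center of level $i'$ are strongly connected in $G_{i'}\subseteq G_i$. Taking $i=0$ gives property 1.

For property 2, let $H[S]$ be strongly connected with $|S|\ge2$, and let $i$ be the smallest level that contributes an edge to it. Then $H[S]\subseteq H_i$, so $S\cap V$ lies within one SCC of $G_i$. Hence $H[S]$ contains no edge of $E_i$ between different classes, and so it contains a center of level $i$. Every such center in $S$ has a neighbor in $S\cap V$, and therefore belongs to the class of that one SCC. So there is exactly one. By the choice of $i$, the set $S$ contains no auxiliary node of a smaller level. This center is thus the unique node of largest rank.

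\paragraph{Running time.}
After each deletion we read off the new classes of every level, in $n^{1+o(1)}$ time. When a class splits, a largest part keeps the center and the other parts get new centers. We scan the edges of $E_i$ at the terminals that moved, and add to $H$ those that now join different classes. A terminal moves only when its class at least halves, which happens $O(\log n)$ times per period. Each edge of $E_i$ enters and leaves $H$ at most once per period.

Including its setup and removal, a period of level $i$ therefore causes $O(2^ik\log n)$ updates to $H$. Apart from reading off the classes, it takes $m^{1+o(1)}$ time. We charge both to the $2^ik$ updates preceding the period. Before the first restart of level $i$, the graph $G_i$ is empty and there is nothing to maintain. Summing over the $O(\log n)$ levels completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
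Let $\gamma=\eps/5$ and $k=\lceil n^\gamma\rceil$. Maintain $\cB$ and $H$ by Lemma~\ref{lem:rank}, and store $H$ in the data structure of Proposition~\ref{prop:ranked}, with one round per update of $G$. If $\delta'$ is the constant from that proposition, the amortized update time is
\[
 \OO\big(n^{1+\gamma}+m/n^{\delta'}\big)+m^{1+o(1)}/n^\gamma .
\]
Since $n^{1+\eps}\le m\le n^2$, this is $O(m^{1-\delta})$ for some $\delta>0$ that depends only on $\eps$.

For a query $(u,v)$, let $W$ consist of $u$, $v$ and the endpoints of the edges in $\cB$. Compute the reachability relation of $H$ on $W$, add the edges of $\cB$, and search the resulting graph on $W$. This is correct because a path in $G$ splits into edges of $\cB$ and paths in $G-\cB$ between nodes of $W$. The time is $\OO(n^{1+2\gamma})=O(n^{1+\eps/2})$.
\end{proof}

\begin{remark}[The Range of Densities]\label{rem:opt}
The $k$-Cycle hypothesis \cite{AHRVW19,GVW20} says that for every $\eta>0$ there is a $k$ such that detecting a directed $k$-cycle in an $m$-edge graph cannot be done in $O(m^{2-\eta})$ time, even with randomization. It implies that no single $\delta>0$ gives $O(m^{1-\delta})$ update and query time for all $\eps$. To see this, color the nodes randomly with $\mathbb{Z}_k$, keep only the edges from a color to the next, and split each node of color $0$ into a source and a sink. A given $k$-cycle survives with constant probability. Hence $O(m)$ insertions and queries on $O(m)$ nodes detect it. With $\eps=\delta$, these would take $O(m\cdot m^{(1+\delta)(1-\delta)})=O(m^{2-\delta^2})$ time.
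\end{remark}

\section{Matrix Products with Almost-Linear Preprocessing}\label{sec:mm}

In this section we prove Theorem~\ref{thm:mm}. The data structure is built from bilinear identities of the following form.

\begin{definition}\label{def:rule}
Consider variables $x[a,u,\kappa]$ and $y[a,v,\kappa]$, where $a$ takes $\sigma$ values, $u$ and $v$ take $N$ values, and $\kappa$ takes $K$ values. A \emph{rule} with parameters $(\sigma,N,K,S,C,\rho)$ consists of $S$ pairs of linear forms $\alpha_p(x),\beta_p(y)$ and, for each output $o=(a,u,v)$, an identity
\begin{equation}\label{eq:rule}
 \sum_\kappa x[a,u,\kappa]\,y[a,v,\kappa]
 =\sum_{p\in\Gamma_o}c_{o,p}\,\alpha_p(x)\beta_p(y)
 +\sum_{j=1}^{\rho}\alpha'_{o,j}(x)\,\beta'_{o,j}(y).
\end{equation}
Here $|\Gamma_o|\le C$, the $c_{o,p}$ are scalars, and $\alpha'_{o,j},\beta'_{o,j}$ are linear forms. The products in the first sum are \emph{shared}, and those in the second are \emph{private}.
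\end{definition}

A rule thus handles $\sigma$ independent products of an $N\times K$ matrix with a $K\times N$ matrix.

\begin{lemma}\label{lem:rule}
There is an absolute constant $c_0$ with the following property. For every $\gamma\in(0,1]$ there are an $\eta>0$ and a finite field $\K$ of characteristic $2$ such that, for all sufficiently large $N$, there is a rule over $\K$ with
\[
 \sigma\le N^2,\qquad K,C\le N^\gamma,\qquad S\le\sigma N^{1+\gamma},\qquad \rho\le K/N^\eta .
\]
All of its coefficients can be listed in $O(N^{c_0})$ time.
\end{lemma}

The point is that $S$ is close to the number $\sigma N$ of input rows, although there are $\sigma N^2$ outputs.

\subsection{From Rules to a Data Structure}

We split the row index into digits and remove one digit with each rule. The saving $N^\eta$ of a rule is far smaller than the bound $N^\gamma$ on its branching, so we cannot simply repeat one rule. Instead, each rule is chosen to branch much less than any later rule saves.

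\begin{proof}[Proof of Theorem~\ref{thm:mm}]
Let $d=\lceil2(c_0+2)/\eps\rceil$ and $N=\lceil n^{1/d}\rceil$. For $i=d,d-1,\dots,1$, put
\[
 \gamma_i=\min\Big\{\frac\eps4,\ \frac{\eta_{i+1}}{2d},\dots,\frac{\eta_d}{2d}\Big\}.
\]
Lemma~\ref{lem:rule} with $\gamma=\gamma_i$ gives a constant $\eta_i$ and a rule with parameters $(\sigma_i,N,K_i,S_i,C_i,\rho_i)$. The coefficients of all $d$ rules lie in one fixed finite field $\K_0$. We compute in the commutative ring $\F\otimes_{\F_2}\K_0$, at a constant-factor cost.

Pad $X$ and $Y$ with zeros to $N^d=O(n)$ rows and $D_0$ columns, where $D_0$ is a multiple of $K_1\cdots K_d$. Since $K_1\cdots K_d=O(n^{\eps/4})$, we can take $D_0=O(D)$. Let $D_i=D_0/(K_1\cdots K_i)$. An \emph{instance of stage $i$} is a pair $(X',Y')$ of $N^{d-i}\times D_i$ matrices, and its \emph{product} is $X'Y'^{\top}$. The input is the only instance of stage $0$.

\paragraph{Preprocessing.}
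For $i=1,\dots,d$, divide the instances of stage $i-1$ into groups of $\sigma_i$, filling the last group with zero instances. Cut every matrix into an $N\times K_i$ array of blocks of size $N^{d-i}\times D_i$. For each group, substitute these blocks for the variables of rule $i$, and store the values of all its linear forms, shared and private. The $S_i$ pairs of values $(\alpha_p,\beta_p)$ become instances of stage $i$. Finally, store the product of each instance of stage $d$, which is a scalar.

The number $B_i$ of instances created at stage $i$ satisfies $B_0=1$ and
\[
 B_i=\lceil B_{i-1}/\sigma_i\rceil S_i\le(B_{i-1}+N^2)N^{1+\eps/4}.
\]
So $B_i=O(N^{2+i(1+\eps/4)})$. Each group needs $O(N^{c_0})$ additions and scalar multiplications of blocks. The total time is therefore
\[
 O\Big(\sum_{i=1}^dN^{2+i(1+\eps/4)}\cdot N^{c_0}\cdot N^{d-i}D\Big)
 =O\big(N^{c_0+2}\,n^{1+\eps/4}D\big)=O(n^{1+\eps}D).
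\]

\paragraph{Queries.}
Identity~\eqref{eq:rule} is bilinear. It therefore remains true when the variables are blocks and the product of two blocks $X',Y'$ means $X'Y'^{\top}$. Consequently, an entry of the product of an instance of stage $i-1$ is a linear combination of at most $C_i$ entries of products of stage $i$, plus $\rho_i$ inner products of stored rows of length $D_i$. We evaluate the former recursively and the latter directly. The direct part costs $\rho_iD_i\le D_0/N^{\eta_i}$ operations, up to a constant factor.

One query visits at most $C_1\cdots C_{i-1}$ entries of stage $i-1$. By the choice of $\gamma_1,\dots,\gamma_{i-1}$, this is at most $N^{\eta_i/2}$. The whole recursion tree has $O(N^{d\eps/4})=O(n^{\eps/4})$ nodes. Since $D\ge n^\eps$, the query time is
\[
 O\Big(n^{\eps/4}+\sum_{i=1}^dD/N^{\eta_i/2}\Big)=O(D/n^\delta),
 \qquad \delta=\min\Big\{\frac\eps2,\frac{\eta_1}{2d},\dots,\frac{\eta_d}{2d}\Big\}.
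\]
This proves (a).

\paragraph{Sparse matrices.}
For (b), let $A$ be the sparse matrix, let $\mathcal E$ be its support, and let $Y$ be the $n\times D$ matrix. With $Y$ fixed, the preprocessing and the $m$ queries at $\mathcal E$ form a circuit of additions and scalar multiplications for the linear map
\[
 X\longmapsto\big((XY^{\top})[i,j]\big)_{(i,j)\in\mathcal E}.
\]
This circuit can be written down in $O\big((n^{1+\eps}+m/n^\delta)D\big)$ time. Reversing its wires gives a circuit for the transposed map; this is the transposition principle \cite{BCS97}. Since
\[
 \sum_{(i,j)\in\mathcal E}A[i,j]\,(XY^{\top})[i,j]=\sum_{i,\kappa}(AY)[i,\kappa]\,X[i,\kappa],
\]
the transposed map sends the nonzero entries of $A$ to $AY$.
\end{proof}

\subsection{Construction of the Rule}

We encode all the $x$-variables in one Laurent polynomial $U$ and all the $y$-variables in another, $V$. The shared products are essentially the values of $UV$ on a grid. For each output there is a substitution under which the wanted variables appear with exponents in a set $\cH$, while the variables of all other products are pushed into a disjoint set $\cL$. The constant term of $UV$ is then the wanted inner product, of length $|\cH|^2$, plus an unwanted inner product of length $|\cL|^2$. We can make $\cL$ much smaller than $\cH$ because, in high dimension, a thin shell can contain far more points than the region below it.

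\begin{proof}[Proof of Lemma~\ref{lem:rule}]
Fix the constants
\[
 T=\lceil11/\gamma\rceil,\qquad \Lambda=8^T,\qquad R=(6T\Lambda)^{2T+4},
\]
and a power of two $q$ with $3T\Lambda R\le q<6T\Lambda R$. Let $\K=\F_{q^2}$. By the choice of $R$,
\begin{equation}\label{eq:q}
 q^{2T+4}\le R^{2T+5}\qquad\text{and}\qquad q^6\le R^7 .
\end{equation}
Let $s$ be the least multiple of $T$ with $N_0:=R^{Ts}\ge N$, and put $g=s/T$. Then $N_0=O(N)$, and $s$ tends to infinity with $N$. We construct a rule with $N_0$ rows and set the surplus rows to zero.

\paragraph{Indexing the products.}
The squared norms of the vectors in $\{1,\dots,R\}^T$ take at most $TR^2$ values. Hence, for some $\mu\le TR^2$, the set $\cS$ of such vectors with squared norm $\mu$ has size at least $R^{T-2}/T$. For $a,b\in\cS$, the integer $\langle a,b\rangle$ lies in $(0,\mu]$, and it equals $\mu$ only if $a=b$.

Greedily choose $\cC\subseteq\cS^s$ so that any two of its members differ in at least $2g$ of the $s$ positions. Each chosen member excludes at most $2^s|\cS|^{2g}\le2^sR^{2s}$ tuples. Since $R\ge2T$,
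\begin{equation}\label{eq:sigma}
 R^{(T-5)s}\le\sigma:=|\cC|\le N_0 .
\end{equation}
The $\sigma$ independent products are indexed by $\cC$.

\paragraph{Indexing the columns.}
Let $M=\Lambda\mu$ and $\Omega=\{0,\dots,M-1\}^s$. For $a,b\in\cC$ and $k\in\Omega$, define the vector $h_{a,b}(k)$ by
\[
 h_{a,b}(k)_\ell=(k_\ell\bmod\mu)+\lfloor k_\ell/\mu\rfloor\,\langle a_\ell,b_\ell\rangle
 \qquad(1\le\ell\le s).
\]
Then $h_{a,a}(k)=k$, and always $0\le h_{a,b}(k)_\ell\le k_\ell$.

\begin{claim}\label{clm:shell}
For large $s$ there are disjoint sets $\cH,\cL\subseteq\Omega$ such that $\cH\neq\emptyset$, $|\cL|\le2^{1-s/(MT)}|\cH|$, and $h_{a,b}(\cH)\subseteq\cL$ for all distinct $a,b\in\cC$.
\end{claim}

\begin{proof}
For $0\le j\le MT$, let $f(j)$ be the number of $k\in\Omega$ with $\|k\|_1\le jg$. Then $f(0)=1$ and $f(MT)=M^s>2^s$. So some $j\ge1$ satisfies $f(j-1)\le2^{-s/(MT)}f(j)$. Take the largest such $j$. Each later step increases $f$ by a factor less than $2^{s/(MT)}$, and therefore $f(j)\ge(M/2)^s$.

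Call $k$ \emph{regular} if fewer than $g$ of its coordinates are smaller than $\mu$. The number of irregular vectors is at most
\[
 \binom sg\mu^gM^{s-g}\le2^sM^s\Lambda^{-g}=(M/4)^s\le2^{-s}f(j).
\]
Let
\[
 \cL=\{k\in\Omega:\|k\|_1\le(j-1)g\},\qquad
 \cH=\{k\in\Omega\text{ regular}:(j-1)g<\|k\|_1\le jg\}.
\]
For large $s$ we have $|\cH|\ge(1-2^{-s/(MT)}-2^{-s})f(j)\ge f(j)/2$. This gives the bound on $|\cL|=f(j-1)$.

If $a\ne b$ and $k\in\cH$, at least $g$ positions $\ell$ have both $a_\ell\ne b_\ell$ and $k_\ell\ge\mu$. At each of them $h_{a,b}(k)_\ell\le k_\ell-1$. Hence $\|h_{a,b}(k)\|_1\le jg-g$, and $h_{a,b}(k)\in\cL$.
\end{proof}

The columns are indexed by pairs $\kappa=(k,k')\in\cH^2$, so $K=|\cH|^2$. The rows are indexed by $\Sigma^{s\times T}$, where $\Sigma\subseteq\K^*$ is any set of $R$ elements. There are $N_0$ rows.

\paragraph{The encoding.}
Let $z,w$ be $s\times T$ arrays of indeterminates, and let $\zeta,\xi$ be vectors of $s$ indeterminates. For $k\in\mathbb{Z}^s$, write $\zeta^k=\prod_\ell\zeta_\ell^{k_\ell}$. For an $s\times T$ integer array $a$, write $\zeta^{[a]}$ for the array with entries $\zeta_\ell^{a_{\ell,i}}$. The symbol $\circ$ denotes the entrywise product. For $a\in\cC$ and $k\in\cH$, define the monomial
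\[
 \phi_{a,k}(z,\zeta)=\prod_{\ell=1}^s\Big(\zeta_\ell^{\,k_\ell\bmod\mu}\prod_{i=1}^Tz_{\ell,i}^{\lfloor k_\ell/\mu\rfloor a_{\ell,i}}\Big).
\]
By the definition of $h_{a,b}$,
\begin{equation}\label{eq:phi}
 \phi_{a,k}(u\circ\zeta^{[b]},\zeta)=\phi_{a,k}(u,\mathbf 1)\,\zeta^{h_{a,b}(k)} .
\end{equation}

Let $F_{a,k,k'}$ and $G_{a,k,k'}$ be the polynomials in $sT$ variables, of degree less than $R$ in each, that satisfy
\[
 F_{a,k,k'}(u)=x[a,u,(k,k')],\qquad G_{a,k,k'}(v)=y[a,v,(k,k')]
\]
for all $u,v\in\Sigma^{s\times T}$. Their coefficients are linear forms in $x$ and in $y$, respectively. Define
\begin{align*}
 U(z,\zeta,w,\xi)&=\sum_{a\in\cC}\ \sum_{k,k'\in\cH}F_{a,k,k'}(z\circ\zeta^{[-a]})\;\phi_{a,k}(z,\zeta)\;\phi_{a,k'}(w,\xi),\\
 V(z,\zeta,w,\xi)&=\sum_{a\in\cC}\ \sum_{k,k'\in\cH}G_{a,k,k'}(w\circ\xi^{[-a]})\;\phi_{a,k}(z,\zeta)^{-1}\,\phi_{a,k'}(w,\xi)^{-1}.
\end{align*}

\paragraph{Isolating one output.}
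Fix an output $o=(b,u,v)$. Substitute $z=u\circ\zeta^{[b]}$ and $w=v\circ\xi^{[b]}$. This turns $U$ and $V$ into Laurent polynomials $U_o,V_o$ in $\zeta,\xi$. Write $U_o=U^{=}+U^{\ne}$ and $V_o=V^{=}+V^{\ne}$, separating the terms with $a=b$ from those with $a\ne b$. By~\eqref{eq:phi},
\[
 U^{=}=\sum_{k,k'\in\cH}e_{k,k'}\,x[b,u,(k,k')]\,\zeta^k\xi^{k'},\qquad
 V^{=}=\sum_{k,k'\in\cH}e_{k,k'}^{-1}\,y[b,v,(k,k')]\,\zeta^{-k}\xi^{-k'},
\]
where $e_{k,k'}=\phi_{b,k}(u,\mathbf 1)\,\phi_{b,k'}(v,\mathbf 1)\in\K^*$.

In a term of $U^{\ne}$, only the last factor involves $\xi$. By~\eqref{eq:phi} and Claim~\ref{clm:shell}, every exponent of $\xi$ in $U^{\ne}$ lies in $\cL$. Likewise, only the middle factor of a term of $V^{\ne}$ involves $\zeta$, so every exponent of $\zeta$ in $V^{\ne}$ lies in $-\cL$. Because $\cH$ and $\cL$ are disjoint, neither $U^{\ne}V^{=}$ nor $U^{=}V^{\ne}$ has a constant term. Writing $[\cdot]$ for the extraction of a coefficient, we obtain
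\begin{equation}\label{eq:ct}
 \sum_{\kappa\in\cH^2}x[b,u,\kappa]\,y[b,v,\kappa]
 =[\zeta^0\xi^0](U_oV_o)
 -\sum_{l,l'\in\cL}\big([\zeta^l\xi^{l'}]U^{\ne}\big)\big([\zeta^{-l}\xi^{-l'}]V^{\ne}\big).
\end{equation}
The last sum is the constant term of $U^{\ne}V^{\ne}$: the first factor forces $l'\in\cL$, and the second forces $l\in\cL$. Its $\rho=|\cL|^2$ terms are the private products.

\paragraph{The shared products.}
It remains to express the constant term of $U_oV_o$ through a common pool of products. Consider the exponent of $\zeta_\ell$ in a term of $U_oV_o$. The factor $F$ contributes $\langle\psi,b_\ell-a_\ell\rangle$ for some $\psi\in\{0,\dots,R-1\}^T$, which is less than $TR^2$ in absolute value. The factors $\phi$ contribute a difference of two numbers in $[0,M)$. The same holds for $\xi_\ell$, with $G$ in place of $F$. So all exponents have absolute value less than $M+TR^2<q^2-1$.

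For an integer $e$ in this range, $\sum_{t\in\K^*}t^e$ is $0$ if $e\ne0$. If $e=0$, it is $q^2-1$, which is $1$ in $\K$. Hence
\begin{equation}\label{eq:avg}
 [\zeta^0\xi^0](U_oV_o)=\sum_{\zeta,\xi\in(\K^*)^s}(UV)\big(u\circ\zeta^{[b]},\ \zeta,\ v\circ\xi^{[b]},\ \xi\big).
\end{equation}
This sum has at most $q^{4s}$ terms, and all coordinates of its points are nonzero.

Let $V'=V\cdot\prod_{\ell,i}(z_{\ell,i}w_{\ell,i})^{\Lambda R}$. Every exponent of a variable $z_{\ell,i}$ or $w_{\ell,i}$ lies in $[0,\Lambda R)$ in $U$, and in $(-\Lambda R,R)$ in $V$. So for fixed $\zeta,\xi$, both $U$ and $V'$ are polynomials in $z,w$. Moreover, $UV'$ has total degree less than $3T\Lambda R\le q$ in each of the $2s$ rows $z_\ell$ and $w_\ell$. We take as the shared products
\[
 U(z,\zeta,w,\xi)\cdot V'(z,\zeta,w,\xi),\qquad z,w\in\F_q^{s\times T},\quad\zeta,\xi\in(\K^*)^s .
\]
There are $S\le q^{(2T+4)s}$ of them.

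Fix $\theta\in\K\setminus\F_q$. Every point of $\K^T$ has the form $p+\theta p'$ with $p,p'\in\F_q^T$. If a polynomial $P$ in $T$ variables has total degree less than $q$, then so does the univariate polynomial $t\mapsto P(p+tp')$. By Lagrange interpolation, $P(p+\theta p')$ is a linear combination of the $q$ values $P(p+tp')$ with $t\in\F_q$, and the coefficients do not depend on $P$. All of these points lie in $\F_q^T$.

Apply this to $UV'$ in each of the $2s$ rows in turn. Each term of~\eqref{eq:avg} is a fixed scalar multiple of a value of $UV'$, and so it is a linear combination of at most $q^{2s}$ shared products. Together with~\eqref{eq:ct}, this gives identity~\eqref{eq:rule} with $C\le q^{6s}$.

\paragraph{Parameters.}
We have $M\le q^2$, so $K\le q^{4s}$. By~\eqref{eq:q} and~\eqref{eq:sigma},
\[
 \sigma\le N_0,\qquad K,C\le R^{7s}=N_0^{7/T},\qquad
 S\le R^{(2T+5)s}\le\sigma R^{(T+10)s}=\sigma N_0^{1+10/T}.
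\]
Since $N_0=O(N)$ and $11/T\le\gamma$, these imply the stated bounds for large $N$. By Claim~\ref{clm:shell}, for large $s$,
\[
 \frac\rho K\le4\cdot2^{-2s/(MT)}\le2^{-s/(MT)}=N_0^{-\eta}\le N^{-\eta},
 \qquad\text{where }\eta=\frac1{MT^2\log_2R}.
\]

Finally, the sets $\cS^s$, $\Omega$ and $\Sigma^{s\times T}$ have at most $N_0$ elements, and there are at most $N_0^3$ shared products. Every step above is a greedy selection, an interpolation, an expansion or an evaluation over products of a bounded number of these sets. Carrying them out directly takes $O(N^{c_0})$ time, with $c_0$ independent of $\gamma$.
\end{proof}

\section{Bottleneck Paths and More}\label{sec:more}

In this section we prove the three parts of Theorem~\ref{thm:more}.

\subsection{Incremental/Decremental Algorithm for \texorpdfstring{$\stBP$}{stBP}}

The $\stBP$ problem asks for the largest $\beta$ such that $s$ reaches $t\neq s$ along edges of weight at least $\beta$. The answer is $-\infty$ if there is no path. The following reduction is due to \cite{SVXY24}.

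\begin{proof}[Proof of Theorem~\ref{thm:more}(a)]
In the decremental case, start with $\beta=+\infty$, and keep the present edges of weight at least $\beta$ in the data structure of Theorem~\ref{thm:main}. Initially and after each deletion, repeat the following while $s$ does not reach $t$ and some present edge is lighter than $\beta$: lower $\beta$ to the largest weight of such an edge, and insert all present edges of this weight. The optimum never increases. So it equals $\beta$ if $s$ now reaches $t$, and it is $-\infty$ otherwise.

In the incremental case, start with $\beta=-\infty$, and keep the edges of weight greater than $\beta$. After each insertion, repeat the following while $s$ reaches $t$: raise $\beta$ to the smallest stored weight, and delete all stored edges of this weight. When the loop ends, $\beta$ is the optimum.

In both cases an edge enters and leaves the data structure at most once, and there are $O(m)$ queries. The total time is $O(m^{2-\delta})$.
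\end{proof}

\subsection{Fully Dynamic Strong Connectivity and Cycle Detection}

\begin{proof}[Proof of Theorem~\ref{thm:more}(b)]
Run the algorithm of Theorem~\ref{thm:main}. It maintains the SCCs of $G_0=G-\cB$. It can also compute, in $O(n^{1+\eps/2})$ time, the reachability relation of $G$ on the set $W$ of endpoints of $\cB$. The graph $G$ has a cycle if and only if $G_0$ has an SCC with at least two nodes, or $v$ reaches $u$ for some $(u,v)\in\cB$.

For strong connectivity, store for each node the numbers of its incoming and outgoing edges in $G_0$ that join different SCCs. When an SCC splits, update the counts by scanning the edges at the nodes outside a largest part. This takes $O(m\log n)$ time per period of $k$ updates. It lets us find the source and sink SCCs of $G_0$ in $O(n)$ time.

Suppose that $G_0$ is not strongly connected. Then $G$ is strongly connected if and only if every source SCC and every sink SCC of $G_0$ meets $W$, and all nodes of $W$ reach each other in $G$. The conditions are necessary, since every source SCC needs an entering edge and every sink SCC needs a leaving edge. They are sufficient, since every node reaches a sink SCC and is reached from a source SCC.
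\end{proof}

\subsection{Fully Dynamic Bounded Distances}

\begin{proof}[Proof of Theorem~\ref{thm:more}(c)]
To handle distances up to $h<n$, maintain a graph on $V\times\{0,\dots,h\}$. For each edge $(u,v)$ of weight $w$ and each $0\le i\le h-w$, it has an edge from $(u,i)$ to $(v,i+w)$. If the distance from $u$ to $v$ is at most $h$, it is the least $i$ such that $(u,0)$ reaches $(v,i)$. Otherwise there is no such $i$.

The new graph has $(h+1)n$ nodes and at most $(h+1)m\ge((h+1)n)^{1+\eps/2}$ edges. Each operation becomes at most $h+1$ operations on it. By Theorem~\ref{thm:main} with $\eps/2$, these take $O\big((h+1)^2m^{1-\delta'}\big)$ amortized time for some $\delta'>0$. For $h\le n^{\delta'/4}$, this is $O(m^{1-\delta'/2})$.
\end{proof}

\begin{thebibliography}{AHRVW19}
\small

\bibitem[AHRVW19]{AHRVW19}
B.~Ancona, M.~Henzinger, L.~Roditty, V.~Vassilevska Williams and N.~Wein.
Algorithms and hardness for diameter in dynamic graphs. In \emph{ICALP}, 2019.

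\bibitem[AV26]{AV26}
J.~Alman and V.~Vassilevska Williams.
Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783, 2026.

\bibitem[BCK+24]{BCK24}
J.~van den Brand, L.~Chen, R.~Kyng, Y.~P. Liu, S.~Meierhans, M.~Probst Gutenberg and S.~Sachdeva.
Almost-linear time algorithms for decremental graphs: Min-cost flow from duality. In \emph{FOCS}, 2024.

\bibitem[BCS97]{BCS97}
P.~B\"urgisser, M.~Clausen and M.~A. Shokrollahi.
\emph{Algebraic Complexity Theory}. Springer, 1997.

\bibitem[Beh46]{Beh46}
F.~A. Behrend.
On sets of integers which contain no three terms in arithmetical progression. \emph{Proc. Natl. Acad. Sci. USA}, 32, 1946.

\bibitem[BGKM22]{BGKM22}
V.~Bhargava, S.~Ghosh, M.~Kumar and C.~K. Mohapatra.
Fast, algebraic multivariate multipoint evaluation in small characteristic and applications. In \emph{STOC}, 2022.

\bibitem[BKW19]{BKW19}
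A.~Bj\"orklund, P.~Kaski and R.~Williams.
Generalized Kakeya sets for polynomial evaluation and faster computation of fermionants. \emph{Algorithmica}, 81, 2019.

\bibitem[BNS19]{BNS19}
J.~van den Brand, D.~Nanongkai and T.~Saranurak.
Dynamic matrix inverse: Improved algorithms and matching conditional lower bounds. In \emph{FOCS}, 2019.

\bibitem[BS80]{BS80}
J.~L. Bentley and J.~B. Saxe.
Decomposable searching problems I: Static-to-dynamic transformation. \emph{J. Algorithms}, 1, 1980.

\bibitem[DGY11]{DGY11}
Z.~Dvir, P.~Gopalan and S.~Yekhanin.
Matching vector codes. \emph{SIAM J. Comput.}, 40, 2011.

\bibitem[DI00]{DI00}
C.~Demetrescu and G.~F. Italiano.
Fully dynamic transitive closure: Breaking through the $O(n^2)$ barrier. In \emph{FOCS}, 2000.

\bibitem[Egg63]{Egg63}
L.~C. Eggan.
Transition graphs and the star-height of regular events. \emph{Michigan Math. J.}, 10, 1963.

\bibitem[GVW20]{GVW20}
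M.~Probst Gutenberg, V.~Vassilevska Williams and N.~Wein.
New algorithms and hardness for incremental single-source shortest paths in directed graphs. In \emph{STOC}, 2020.

\bibitem[KL26]{KL26}
S.~R. Karingula and S.~Lovett.
A simplified proof of polynomial improvements for 3SUM and APSP. arXiv:2610.15663, 2026.

\bibitem[KS23]{KS23}
A.~Karczmarz and P.~Sankowski.
Fully dynamic shortest paths and reachability in sparse digraphs. In \emph{ICALP}, 2023.

\bibitem[Maj26]{Maj26}
R.~Majdoddin.
Thin matrix products up to $D\le N^{0.172}$ and lossless reductions for 3SUM, Exact Triangle and APSP, with 3SUM over abelian groups and a dichotomy for coordinatewise problems. arXiv:2610.17420, 2026.

\bibitem[OAI26]{OAI26}
OpenAI.
An upper bound of $9/4$ for the matrix multiplication exponent. Preprint, 2026.

\bibitem[RZ08]{RZ08}
L.~Roditty and U.~Zwick.
Improved dynamic reachability algorithms for directed graphs. \emph{SIAM J. Comput.}, 37, 2008.

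\bibitem[RZ16]{RZ16}
L.~Roditty and U.~Zwick.
A fully dynamic reachability algorithm for directed graphs with an almost linear update time. \emph{SIAM J. Comput.}, 45, 2016.

\bibitem[San04]{San04}
P.~Sankowski.
Dynamic transitive closure via dynamic matrix inverse. In \emph{FOCS}, 2004.

\bibitem[Sch81]{Sch81}
A.~Sch\"onhage.
Partial and total matrix multiplication. \emph{SIAM J. Comput.}, 10, 1981.

\bibitem[Sub26]{Dual26}
Subquadratic time matrix multiplication data structures beyond the dual exponent, with applications. arXiv:2612.46974.

\bibitem[SVXY24]{SVXY24}
B.~Saha, V.~Vassilevska Williams, Y.~Xu and C.~Ye.
Fine-grained optimality of partially dynamic shortest paths and more. arXiv:2407.09651, 2024.

\end{thebibliography}
\end{document}
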